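\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fW}{\mathfrak W}

\begin{document}

\title[Hardy Operators and Two Weight Inequalities]
{Hardy Operators in Several Variables and Two Weight Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give $\R^n$ the coordinatewise order, and let $\sigma,\omega$ be measures on it.
The Hardy operator is $I(f\sigma)(x)=\int_{y\le x}f\,d\sigma$. For all $n$ and all
$1<p<q<\infty$ we prove that
\[
\|I(\cdot\,\sigma)\|_{L^p(\sigma)\to L^q(\omega)}\simeq
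\sup_a\ \sigma(\{y\le a\})^{1/p'}\omega(\{x\ge a\})^{1/q}.
\]
In the same range we characterize the two weight inequalities for product
fractional integrals and strong fractional maximal functions. The Hardy inequality
in two variables was characterized by Sawyer in 1985. We show that for $p=q$ his
theorem stops there. In three variables, testing on boxes still characterizes the
weak type inequality, but testing on all measurable sets does not imply the strong
type. In four variables the problem contains the two weight problem for an
arbitrary non-negative matrix. The positive results come from an induction on the
number of parameters, resembling that of Lacey and Terwilleger, and from covering
lemmas valid for arbitrary measures.
\end{abstract}

\maketitle

\section{Introduction}

We determine how much of the two weight theory of the Hardy operator survives in
three and more variables. In one variable the inequality is governed by a single
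condition, as in the theorems of Muckenhoupt \cite{Mu} and Bradley \cite{Br}.
In two variables it was characterized by Sawyer \cite{S}, by three conditions.
The extension of Sawyer's theorem to more variables has been a standing question
since then; see \cite{KP,KMP} for accounts. The characterizations known to us for
$n\ge3$ all impose some structure on the weights, most often that one of them be a
product of functions of one variable.

For $x,y\in\R^n$, write $y\le x$ if $y_i\le x_i$ for all $i$. The \emph{boxes} are
the sets
\[
R_a:=\{y\mid y\le a\},\qquad R_a^*:=\{x\mid x\ge a\},\qquad a\in\R^n .
\]
For a measure $\mu$, set $I\mu(x):=\mu(R_x)$ and $I^*\mu(y):=\mu(R_y^*)$.
Given $\sigma$-finite Borel measures $\sigma$ and $\omega$, let $\fN$ be the best
constant in
\begin{equation}\label{e.hardy}
\|I(f\sigma)\|_{L^q(\omega)}\le\fN\,\|f\|_{L^p(\sigma)},
\end{equation}
and let
\[
\fA:=\sup_a\ \sigma(R_a)^{1/p'}\omega(R_a^*)^{1/q}.
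\]
The classical setting is that of \emph{weights}, by which we mean locally
integrable non-negative densities on $(0,\infty)^n$.

\begin{theorem}\label{t.hardy}
Let $n\ge1$, $1<p<q<\infty$ and $\epsilon=1/p-1/q$. Then
\[
\fA\le\fN\le(1-2^{-\epsilon})^{-n}\,\fA .
\]
\end{theorem}

For weights in two variables, the equivalence $\fN\simeq\fA$ is due to Stepanov and
Ushakova \cite{SU}. One way to read \eqref{e.hardy}, with
$d\sigma=v^{1-p'}dy$, is as a bound for a function in $L^q(\omega)$ by its mixed
derivative $\partial_1\cdots\partial_n$ in $L^p(v)$. Another is as a Carleson
embedding. A point $y$ lies in the rectangle with corners $a\le b$ iff
$(y,-y)\le(b,-a)$. So the case of $2n$ variables shows that, for $p<q$ and any
numbers $w_R\ge0$ attached to countably many closed rectangles,
\[
\sum_R w_R\Bigl(\int_R f\,d\sigma\Bigr)^q\lesssim\|f\|_{L^p(\sigma)}^q
\quad\text{iff}\quad
\sup_S\ \sigma(S)^{q/p'}\sum_{R\supset S}w_R<\infty ,
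\]
where $S$ runs over closed, possibly degenerate, rectangles. Embeddings of this
kind with $p=q=2$, and with $w_R$ of product form, arise in the study of Dirichlet
spaces on the polydisc \cite{AMPVZ,PP}.

The proof applies to other kernels. Write points of
$\R^{d_1}\times\cdots\times\R^{d_n}$ as $x=(x_1,\dots,x_n)$, use the maximum norm
in each factor, and fix $\gamma_1,\dots,\gamma_n>0$. For $r\in(0,\infty)^n$ put
$r^\gamma:=\prod_j r_j^{\gamma_j}$ and
\[
Q_{c,r}:=\{x\mid |x_j-c_j|<r_j\text{ for all }j\},\qquad
s_{c,r}(x):=\prod_j(r_j+|x_j-c_j|)^{-\gamma_j}.
\]
The product fractional integral and the strong fractional maximal function are
\begin{gather*}
T(f\sigma)(x):=\int\prod_j|x_j-y_j|^{-\gamma_j}f(y)\,d\sigma(y),\\
M(f\sigma)(x):=\sup_{Q_{c,r}\ni x}r^{-\gamma}\int_{Q_{c,r}}|f|\,d\sigma .
\end{gather*}

\begin{theorem}\label{t.frac}
For $1<p<q<\infty$ and all $\sigma$-finite Borel measures $\sigma,\omega$,
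\begin{align}
\|T(\cdot\,\sigma)\|_{L^p(\sigma)\to L^q(\omega)}&\simeq
\sup_{c,r}\ r^\gamma\|s_{c,r}\|_{L^{p'}(\sigma)}\|s_{c,r}\|_{L^q(\omega)},
\label{e.T}\\
\|M(\cdot\,\sigma)\|_{L^p(\sigma)\to L^q(\omega)}&\simeq
\sup_{c,r}\ \sigma(Q_{c,r})^{1/p'}\|s_{c,r}\|_{L^q(\omega)}.\label{e.M}
\end{align}
\end{theorem}

In one parameter, criteria of this form go back to \cite{GK,SWh,Wh}. In several
parameters, Sawyer and Wang \cite{SW} studied conditions with tails, and showed that
the rectangle condition without tails is not sufficient. Earlier sufficiency
theorems assume product structure, reverse doubling or a power bump
\cite{KMP,SW,SW2,TY}. Theorem~\ref{t.frac} has no side condition.

We come to the case $p=q$. Consider the testing inequalities
\[
\|I(\one_F\sigma)\|_{L^p(\omega)}\le C\sigma(F)^{1/p},\qquad
\|I^*(\one_G\omega)\|_{L^{p'}(\sigma)}\le C\omega(G)^{1/p'} .
\]
Let $\fT,\fT^*$ be the best constants when $F=R_a$ and $G=R_a^*$ are boxes, and let
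$\fS,\fS^*$ be the best constants when $F$ and $G$ are arbitrary Borel sets.
Sawyer's theorem implies that $\fN\simeq\fA+\fT+\fT^*$ for weights in two
variables. In fact he needs less, since he integrates on the left only over the
box being tested. Let $\fW$ be the best constant in the weak type inequality
\[
\lambda\,\omega(\{I(f\sigma)>\lambda\})^{1/p}\le\fW\,\|f\|_{L^p(\sigma)},
\qquad\lambda>0,
\]
and let $\fR$ be the best constant when $f$ is restricted to indicator functions.

\begin{theorem}\label{t.three}
Let $1<p=q<\infty$.
\begin{enumerate}
\item[(a)] For $n=3$ we have $\fR\simeq\fA$ and $\fW\simeq\fA+\fT^*$.
\item[(b)] For each $n\ge3$ there are weights with $\fA+\fS+\fS^*<\infty$ and
$\fN=\infty$.
\end{enumerate}
\end{theorem}

Part (a) carries the weak type theory from two variables to three. Part (b) rules
out Sawyer's conditions, and also their strengthening to unions of boxes, which is
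the usual remedy in the product setting. Examples in which one of the two testing
conditions alone is insufficient were known \cite{S,AMPVZ}; here both hold. One
more variable destroys part (a) as well.

\begin{theorem}\label{t.four}
Let $n\ge4$.
\begin{enumerate}
\item[(a)] For each $1<p=q<\infty$ there are weights with $\fA+\fT+\fT^*<\infty$
and $\fR=\infty$.
\item[(b)] Let $(a_{ji})$ be a finite matrix of non-negative integers with no zero
row or column. There are sets $Y_i,X_j\subset\mathbb Z^n$, all of the same
cardinality $N$ and depending only on the matrix, with the following property.
Take any positive numbers $\sigma_i,\omega_j$, and form $\sigma$ and $\omega$ by
spreading the mass $\sigma_i$ evenly over $Y_i$ and the mass $\omega_j$ evenly over
$X_j$. Then for all $1<q\le p<\infty$, the best constant in
\[
\Bigl[\sum_j\Bigl|\sum_i a_{ji}f_i\sigma_i\Bigr|^q\omega_j\Bigr]^{1/q}
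\le C\Bigl[\sum_i|f_i|^p\sigma_i\Bigr]^{1/p}
\]
is exactly $N\fN$.
\end{enumerate}
\end{theorem}

Thus for $n\ge4$ the line $p=q$ is a sharp boundary. When $p<q$ one box decides.
When $q\le p$, any criterion for \eqref{e.hardy} is also a criterion for general
non-negative matrices. For $n=3$ and $q\le p$ we do not obtain a criterion for the
strong type inequality.

The use of induction on parameters for $p<q$ is suggested by the work of Lacey and Terwilleger
\cite{LT} on Hankel operators, which builds on Ferguson and Lacey \cite{FL}. They
place between the rectangle condition and product $BMO$ a norm $BMO_{-1}$ in which
one coordinate is held fixed. The induction hypothesis controls that norm. The
remaining step is assigned to a covering lemma of Journ\'e \cite{J} and Pipher
\cite{Pi}, in which an arbitrarily small power makes a sum over generations
converge. Our argument for $p<q$ has a similar shape. The Nehari theorem stated in \cite{FL,LT} is
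treated as an open problem in \cite{HTV,BP}, and nothing below depends on it.

Our intermediate norm is called $\fN_{-1}$, and our small power is $1/p-1/q$.
Since the measures are arbitrary, dyadic intervals have to be replaced by intervals
obtained by bisecting mass. That device is due to Christ and Kiselev \cite{CK}, and
it was iterated over several parameters by Bulj and Kova\v c \cite{BK}. Those
authors truncate an operator already known to be bounded; we have no such operator,
and use only the blocks that lie off the diagonal. When $p=q$ the small power is
gone. It is replaced by a covering lemma that is special to three variables, stated
in Section~\ref{s.cover}. A similar break between three and four coordinates is
known for incidences of points and boxes \cite{Ch,BCSTT,CH}, and it guided our
arguments.

Functions are non-negative, and $0\cdot\infty=0$. Constants implied by $\lesssim$
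and $\simeq$ may depend on exponents and dimensions, but never on the measures.

\section{The Lower Bounds}\label{s.lower}

These are routine. If $F\subset R_a$ has finite measure, then
$I(\one_F\sigma)\ge\sigma(F)$ on $R_a^*$. Letting $F$ increase to $R_a$ gives
$\fA\le\fN$ for all $p,q$, and $\fA\le\fR\le\fW$ when $p=q$. The same observation
gives $\fA\le\fT$ when $\sigma$ is finite. Integrating the weak type bound over a
set $G$ of finite measure, we find
\[
\int f\,I^*(\one_G\omega)\,d\sigma=\int_G I(f\sigma)\,d\omega
\le p'\,\fW\,\|f\|_{L^p(\sigma)}\,\omega(G)^{1/p'} .
\]
So $\fT^*\le\fS^*\le p'\fW$.

For \eqref{e.T}, note that
$r_j|x_j-y_j|\le(r_j+|x_j-c_j|)(r_j+|y_j-c_j|)$. Hence the kernel of $T$ dominates
the rank one kernel $r^\gamma s_{c,r}(x)s_{c,r}(y)$, whose norm is the quantity on
the right of \eqref{e.T}. For \eqref{e.M}, the rectangle with center $c$ and radii
$r_j+|x_j-c_j|$ contains both $x$ and $Q_{c,r}$. Hence
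$M(\one_F\sigma)\ge\sigma(F)s_{c,r}$ for every $F\subset Q_{c,r}$.

\section{Kernels, $\fN$ and $\fN_{-1}$}

Until Section~\ref{s.diag} we assume $p<q$, and we put
\[
\epsilon:=\frac1p-\frac1q=\frac1p+\frac1{q'}-1,\qquad
C_\epsilon:=(1-2^{-\epsilon})^{-1}.
\]
The induction is easiest to run for general kernels. Let $(Y,\sigma)$ and
$(X,\omega)$ be $\sigma$-finite measure spaces. For measurable $K\ge0$ on
$X\times Y$, set
\[
\|K\|:=\sup\iint K(x,y)f(y)g(x)\,d\sigma(y)\,d\omega(x),
\]
the supremum being over $\|f\|_{L^p(\sigma)}=\|g\|_{L^{q'}(\omega)}=1$. This is the
norm from $L^p(\sigma)$ to $L^q(\omega)$ of the operator with kernel $K$. It is
monotone and subadditive in $K$, and it respects increasing limits.

Given measurable maps $\phi:X\to\R^n$ and $\psi:Y\to\R^n$, define
\begin{align*}
\fN(K)&:=\|K\one_{\{\psi(y)\le\phi(x)\}}\|,\\
\fN_{-1}(K)&:=\sup_{t\in\R}\
\|K\one_{\{\psi(y)\le\phi(x)\}}\one_{\{\psi_n(y)\le t\le\phi_n(x)\}}\|,\\
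\fB(K)&:=\sup_{a\in\R^n}\|K\one_{\{\psi(y)\le a\le\phi(x)\}}\|.
\end{align*}
Clearly $\fB(K)\le\fN_{-1}(K)\le\fN(K)$. In $\fN_{-1}$ the last coordinates are
separated by a fixed number, so that only $n-1$ comparisons between $x$ and $y$
remain. In $\fB$ none remain.

\begin{proposition}\label{p.main}
We have $\fN(K)\le C_\epsilon^{\,n}\,\fB(K)$.
\end{proposition}

For $n=0$ there is nothing to prove. In the next two sections we assume the
proposition for $n-1$ coordinates and all kernels, and deduce it for $n$.

\section{The $\fN_{-1}$ Upper Bound}

We claim that
\begin{equation}\label{e.minus}
\fN_{-1}(K)\le C_\epsilon^{\,n-1}\,\fB(K).
\end{equation}
Fix $t$, and let $K_t:=K\one_{\{\psi_n(y)\le t\le\phi_n(x)\}}$. Let $\phi',\psi'$
consist of the first $n-1$ coordinates of $\phi,\psi$. Where $K_t\ne0$, the
relations $\psi(y)\le\phi(x)$ and $\psi'(y)\le\phi'(x)$ are the same. The induction
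hypothesis, applied to $K_t$, gives
\[
\|K_t\one_{\{\psi(y)\le\phi(x)\}}\|\le C_\epsilon^{\,n-1}
\sup_{a'\in\R^{n-1}}\|K_t\one_{\{\psi'(y)\le a'\le\phi'(x)\}}\|.
\]
The last kernel is the one in the definition of $\fB(K)$ with $a=(a',t)$. This
proves \eqref{e.minus}.

\section{The $\fN$ Upper Bound}

To finish the proof of Proposition~\ref{p.main} we show that
\begin{equation}\label{e.full}
\fN(K)\le C_\epsilon\,\fN_{-1}(K).
\end{equation}
Take $f$ and $g$ of norm one. Let $\tau_f$ be the image of $f^p\sigma$ under
$\psi_n$, and $\tau_g$ the image of $g^{q'}\omega$ under $\phi_n$. These are
probability measures on $\R$, and so is
\[
\tau:=\frac1{1+\epsilon}\Bigl(\frac{\tau_f}p+\frac{\tau_g}{q'}\Bigr).
\]
The inequality of arithmetic and geometric means gives
$\tau_f(J)^{1/p}\tau_g(J)^{1/q'}\le\tau(J)^{1+\epsilon}$ for every interval $J$.

Apply Lemma~\ref{l.one} to $\tau$, to get intervals $J\in\mathcal J$ and points
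$t_J$. Since $\tau_f\otimes\tau_g$ is absolutely continuous with respect to
$\tau\otimes\tau$, almost every pair $(y,x)$ with $f(y)g(x)>0$ and
$\psi(y)\le\phi(x)$ satisfies
\[
\psi_n(y),\phi_n(x)\in J,\qquad \psi_n(y)\le t_J\le\phi_n(x)
\]
for some $J\in\mathcal J$. To the pairs belonging to $J$ we apply the definition of
$\fN_{-1}(K)$, with $t=t_J$ and the functions $f\one_{\{\psi_n\in J\}}$ and
$g\one_{\{\phi_n\in J\}}$. The result is
\begin{align*}
\iint_{\psi(y)\le\phi(x)}Kfg\,d\sigma\,d\omega
&\le\fN_{-1}(K)\sum_{J\in\mathcal J}\tau_f(J)^{1/p}\tau_g(J)^{1/q'}\\
&\le\fN_{-1}(K)\sum_{J\in\mathcal J}\tau(J)^{1+\epsilon}
\le C_\epsilon\,\fN_{-1}(K).
\end{align*}
This is \eqref{e.full}, and the induction is complete.

\subsection*{The Hardy Operator}
Take $K=1$, and let $\phi$ and $\psi$ be the identity. Then $\fN(K)=\fN$ and
$\fB(K)=\fA$. This proves Theorem~\ref{t.hardy}.

\subsection*{The Fractional Integral}
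It is enough to bound the norm of
$K_\eta(x,y):=\prod_j(\eta+|x_j-y_j|)^{-\gamma_j}$ uniformly in $\eta>0$. We use
the proposition twice.

Let $d=d_1+\cdots+d_n$. Cover the pairs $(x,y)$ by $2^d$ regions, according to the
order of each scalar coordinate of $x$ and $y$. Each region has the form
$\psi(y)\le\phi(x)$, where $\phi=\psi$ changes the signs of some coordinates. The
proposition reduces us to the pairs for which every scalar coordinate of a fixed
point $c$ lies between the corresponding coordinates of $x$ and $y$. For such
pairs $|x_j-y_j|\ge\max(|x_j-c_j|,|y_j-c_j|)$. Therefore
\[
\|K_\eta\|\lesssim\sup_c\Bigl\|\prod_j\max(u_j,v_j)^{-\gamma_j}\Bigr\|,
\]
where $u_j:=\eta+|x_j-c_j|$ and $v_j:=\eta+|y_j-c_j|$.

Now fix $c$, and cover the pairs by $2^n$ regions, according to the order of $u_j$
and $v_j$. Apply the proposition with $(\phi_j,\psi_j)=\pm(u_j,v_j)$. We are
reduced to the pairs for which a fixed number $r_j$ lies between $u_j$ and $v_j$,
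for each $j$. If there are any such pairs, then $r_j>0$, and they satisfy
\[
(r_j+|x_j-c_j|)(r_j+|y_j-c_j|)\le4r_j\max(u_j,v_j).
\]
On them the kernel is at most a constant times $r^\gamma s_{c,r}(x)s_{c,r}(y)$.
This proves \eqref{e.T}.

\subsection*{The Maximal Function}
At the cost of a constant, we may use closed rectangles with rational centers and
radii. By monotone convergence we may use only finitely many of them. For $x$ in
their union, choose measurably one rectangle $Q(x)\ni x$, with radii $r(x)$, at
which the maximum is attained. It remains to bound the norm of the kernel
$r(x)^{-\gamma}\one_{Q(x)}(y)$.

The relation $y\in Q(x)$ reads $\psi(y)\le\phi(x)$ in $\R^{2d}$, where
$\psi(y)=(y,-y)$, and $\phi(x)$ lists the upper corner of $Q(x)$ and the negative
of its lower corner. So the proposition reduces us to the kernels
\[
r(x)^{-\gamma}\one_E(x)\one_S(y),\qquad E:=\{x\mid Q(x)\supset S\},
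\]
where $S$ is a closed rectangle, possibly degenerate. We may assume that $S$ and
$E$ are not empty. Pick $c\in S$, and set $\rho_j:=3\min_{x\in E}r_j(x)$. Then
$S\subset Q_{c,\rho}$. For $x\in E$, both $x$ and $c$ lie in $Q(x)$, so
$\rho_j+|x_j-c_j|\le5r_j(x)$. The kernel is thus at most a constant times
$s_{c,\rho}(x)\one_{Q_{c,\rho}}(y)$. This proves \eqref{e.M}, and with it
Theorem~\ref{t.frac}.

\section{The Diagonal}\label{s.diag}

In this section $p=q$, except in the proof of Theorem~\ref{t.four}(b). We first
prove the positive results in three variables. We then give the examples, with
finitely supported measures, and finally convert them into weights.

\subsection*{The Weak Type Bounds for $n=3$}

Let $\mu,\nu$ be finite measures on $\R^3$, and let
\begin{equation}\label{e.Lambda}
\Lambda:=(\mu\otimes\nu)(\{(y,x)\mid y\le x\})=\int I\mu\,d\nu .
\end{equation}
Set $\delta:=10^{-6}$. Call a pair $y\le x$ \emph{good} if there is a point $z$,
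with $z_i\in\{y_i,x_i\}$ for each $i$, such that
\begin{equation}\label{e.good}
\mu(R_z)\ge\delta\mu(R_x),\qquad\nu(R_z^*)\ge\delta\nu(R_y^*).
\end{equation}
The good pairs form a Borel set. Lemma~\ref{l.good} says that its measure is at
least $\Lambda/2$.

We first prove $\fR\lesssim\fA$. Let $\mu=\one_F\sigma$ and $\nu=\one_G\omega$,
where $F$ and $G$ have finite measure. For a good pair,
\[
\delta\,\mu(R_x)^{1/p'}\nu(R_y^*)^{1/p}\le\sigma(R_z)^{1/p'}\omega(R_z^*)^{1/p}
\le\fA .
\]
Almost every pair $y\le x$ has $\mu(R_x)>0$ and $\nu(R_y^*)>0$. By H\"older's
inequality,
\begin{align*}
\frac\Lambda2&\le\frac{\fA}{\delta}
\Bigl[\iint_{y\le x}\frac{d\mu(y)\,d\nu(x)}{\mu(R_x)}\Bigr]^{1/p'}
\Bigl[\iint_{y\le x}\frac{d\mu(y)\,d\nu(x)}{\nu(R_y^*)}\Bigr]^{1/p}\\
&\le\frac{\fA}{\delta}\,\omega(G)^{1/p'}\sigma(F)^{1/p}.
\end{align*}
If $G\subset\{I(\one_F\sigma)>\lambda\}$, then $\Lambda\ge\lambda\omega(G)$. Hence
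$\fR\le2\fA/\delta$.

Next, assume that $\fA$ is finite. We show that $\fW\lesssim\fT^*$. By monotone
convergence we may take $f$ bounded and supported on a set of finite measure. Put
$\mu=f\sigma$. The bound on $\fR$ shows that
\[
B:=\sup_{\lambda>0}\lambda^p\omega(\{I\mu>\lambda\})
\]
is finite. Fix $\lambda$, and set
\[
G:=\{I\mu>\lambda\},\qquad Z:=\{I\mu>\delta\lambda\},\qquad\nu:=\one_G\omega .
\]
The set $Z$ has finite measure, and contains $R_z^*$ whenever it contains $z$. Let
$W\subset Z$ be the countable set given by Lemma~\ref{l.cover}, and put
\[
H(y):=\sup_{w\in W}\omega(R_y^*\cap R_w^*)=\sup_{w\in W}I^*(\one_{R_w^*}\omega)(y).
\]
The testing condition and the packing estimate of that lemma give
\begin{equation}\label{e.H}
\int H^{p'}d\sigma\le(\fT^*)^{p'}\sum_{w\in W}\omega(R_w^*)
\lesssim(\fT^*)^{p'}\omega(Z).
\end{equation}

Suppose that $(y,x)$ is good, with $x\in G$, and let $z$ be as in \eqref{e.good}.
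The first inequality there shows that $z\in Z$. Since $y\le z$, the covering
property of $W$ and the second inequality give
\[
H(y)\ge\sup_{w\in W}\omega(R_z^*\cap R_w^*)\ge\frac\delta2\,\omega(R_z^*)
\ge\frac{\delta^2}2\,\nu(R_y^*).
\]
So, for every $y$, the points $x$ that form a good pair with $y$ have
$\nu$ measure at most $2\delta^{-2}H(y)$. Using \eqref{e.H}, we get
\[
\lambda\omega(G)\le\Lambda\le\frac4{\delta^2}\int fH\,d\sigma
\lesssim\fT^*\|f\|_{L^p(\sigma)}\,\omega(Z)^{1/p'} .
\]
Multiply by $\lambda^{p-1}$ and take the supremum over $\lambda$. This gives
$B\lesssim\fT^*\|f\|_{L^p(\sigma)}B^{1/p'}$. As $B$ is finite,
$B^{1/p}\lesssim\fT^*\|f\|_{L^p(\sigma)}$. Together with Section~\ref{s.lower},
this proves Theorem~\ref{t.three}(a).

\subsection*{The Strong Type for $n=3$}

For each integer $L\ge1$ we construct finitely supported measures with
\begin{equation}\label{e.ex3}
\fS+\fS^*\lesssim1,\qquad\fN\ge(L+1)^{1/p}.
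\end{equation}
Let $D=2^L$. A \emph{node} is a dyadic interval $y\subset[0,1]$ of length
$2^{-d(y)}$, where $1\le d(y)\le D$. We call $d(y)$ its depth. For $0\le l\le L$,
and a node $u$ whose depth is a multiple of $2^l$, let
\[
P_{u,l}:=\{y\mid y\supset u,\ d(y)>d(u)-2^l\}.
\]
This is a \emph{path of level $l$}. It consists of $2^l$ nodes, of consecutive
depths. If $a_y<b_y$ are the endpoints of $y$, identify
\[
y\ \text{ with }\ (a_y,-b_y,-d(y)),\qquad
P_{u,l}\ \text{ with }\ (a_u,-b_u,2^l-1-d(u)).
\]
Then $y\le P$ in $\R^3$ iff $y\in P$. Place $\sigma$ on the nodes and $\omega$ on
the paths, with masses
\[
\sigma(y):=2^{d(y)(p'-1)},\qquad\omega(P_{u,l}):=2^{-d(u)}2^{-l(p-1)} .
\]

Take $f(y)=1/\sigma(y)$. Each depth contributes one to $\int f^p\,d\sigma$, so this
integral is $D$. On a path of level $l$ we have $I(f\sigma)=2^l$, and these paths
have total mass $D2^{-l}2^{-l(p-1)}$. Thus $\int I(f\sigma)^p\,d\omega=(L+1)D$,
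which is the lower bound in \eqref{e.ex3}.

The paths of level $l$ through a node $y$ are indexed by the nodes $u\subset y$ of
one fixed depth. Hence
\begin{equation}\label{e.through}
\omega(\{P\mid P\ni y,\ P\text{ of level }l\})=2^{-d(y)}2^{-l(p-1)} .
\end{equation}
Let $F$ be any set of nodes. The masses $\sigma(y)$ grow geometrically along a
path, so
\[
I(\one_F\sigma)(P)^p\lesssim\sum_{y\in P\cap F}\sigma(y)^p .
\]
Integrate in $P$, and sum \eqref{e.through} over $l$. We obtain
\[
\int I(\one_F\sigma)^p\,d\omega\lesssim\sum_{y\in F}\sigma(y)^p2^{-d(y)}=\sigma(F).
\]

Now let $G$ be any set of paths. Let $G_l$ be its part of level $l$, and put
$h_l:=I^*(\one_{G_l}\omega)$. By \eqref{e.through},
\[
\Bigl[\sum_{l'\ge l}h_{l'}(y)\Bigr]^{p'-1}
\lesssim\bigl[2^{-d(y)}2^{-l(p-1)}\bigr]^{p'-1}=\frac{2^{-l}}{\sigma(y)} .
\]
Counting the nodes in each path gives $\sum_y h_l(y)=2^l\omega(G_l)$. By
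telescoping and the mean value theorem,
\begin{align*}
\int\Bigl[\sum_lh_l\Bigr]^{p'}d\sigma
&\le p'\sum_l\int h_l\Bigl[\sum_{l'\ge l}h_{l'}\Bigr]^{p'-1}d\sigma\\
&\lesssim\sum_l2^{-l}\sum_yh_l(y)=\omega(G).
\end{align*}
This proves \eqref{e.ex3}.

\subsection*{The Case of $n=4$}

Both parts of Theorem~\ref{t.four} use the familiar device of digit reversal; see
\cite{Ch}. Consider the grid $\{0,\dots,k-1\}^m$, where $k\ge2$. A \emph{line in
direction $j$} is obtained by fixing all coordinates but the $j$th. For a grid
point $c$ and a line $\ell$, set
\begin{gather*}
v(c):=\sum_jc_jk^{m-j},\qquad h(c):=\sum_jc_jk^{j-1},\\
y(c):=(v(c),-v(c),h(c),-h(c)),\qquad x(\ell):=\max_{c\in\ell}y(c),
\end{gather*}
the maximum being coordinatewise. Then
\begin{equation}\label{e.line}
y(c)\le x(\ell)\quad\text{iff}\quad c\in\ell .
\end{equation}
Indeed, let $\ell$ have direction $j$, and suppose that $y(c)\le x(\ell)$. Then
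$v(c)$ lies between two values of $v$ on $\ell$, which determines the leading
digits $c_1,\dots,c_{j-1}$. In the same way $h(c)$ determines
$c_{j+1},\dots,c_m$. The converse is clear. We now identify grid points and lines
with their images in $\mathbb Z^4$.

\subsubsection*{The Failure of Box Testing.}
Take $m=k$, and let $\beta:=\max(1/p,1/p')<1$. We construct measures with
\begin{equation}\label{e.ex4}
\fT+\fT^*\le4k^\beta,\qquad\fR\ge k .
\end{equation}
There are $N=k^k$ points and $N$ lines. Give each point $\sigma$ mass one, and each
line $\omega$ mass one. If $F$ is the set of all points, then $I(\one_F\sigma)=k$ on
every line, so $\fR\ge k$. If $F$ is a subset of one line, then
\begin{equation}\label{e.star}
\int I(\one_F\sigma)^p\,d\omega\le\sigma(F)^p+k\sigma(F)\le(k^{p-1}+k)\sigma(F).
\end{equation}
The same holds for $I^*$, with $p'$ in place of $p$, and for a set of lines through
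one point.

To deal with larger boxes we add \emph{ballast}. For each two points $y,y'$ that
are not collinear, add $\sigma$ mass $k^pN$ at their coordinatewise maximum. For
each two disjoint lines $x,x'$, add $\omega$ mass $k^{p'}N$ at their coordinatewise
minimum. By \eqref{e.line}, the ballast of $\sigma$ lies below no line, and
therefore below no atom of $\omega$ at all. Likewise the ballast of $\omega$ lies
above no atom of $\sigma$. So the ballast does not affect the bound $\fR\ge k$, or
the left side of either testing inequality.

If $R_a$ contains two points that are not collinear, it contains their ballast, and
then $\int I(\one_{R_a}\sigma)^p\,d\omega\le k^pN\le\sigma(R_a)$. Otherwise the
points in $R_a$ are pairwise collinear. The grid has no triangles, so they lie on
one line, and \eqref{e.star} applies. Thus $\fT\le2k^\beta$. For the same reason,
lines that meet pairwise pass through one point, and the same argument gives
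$\fT^*\le2k^\beta$. This proves \eqref{e.ex4}.

\subsubsection*{An Arbitrary Matrix.}
We prove Theorem~\ref{t.four}(b). We will find disjoint sets $Y_i$, and disjoint
sets $X_j$, all of one size $N$, for which
\begin{equation}\label{e.lift}
\#(Y_i\cap R_x)=\#(X_j\cap R_y^*)=a_{ji},\qquad x\in X_j,\ y\in Y_i .
\end{equation}
The construction is that of an abelian covering of a graph.

Suppose first that the entries are zeros and ones. Let there be $m$ rows and $b$
columns, and put $\Gamma(j):=\{i\mid a_{ji}=1\}$. Take $k=2^b$, and identify
$\{0,\dots,k-1\}$ with the vector space $\mathbb F_2^b$, with basis
$e_1,\dots,e_b$. Let $V$ be the space of grid points $c$ such that each $c_j$ is in
the span of $\{e_i\mid i\in\Gamma(j)\}$. Define
\[
Y_i:=\{c\in V\mid c_1+\cdots+c_m=e_i\}.
\]
As there is no zero column, the sum maps $V$ onto $\mathbb F_2^b$. So the sets
$Y_i$ have the same size $N$.

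Let $X_j$ be the set of lines in direction $j$ that meet $Y_i$ for some
$i\in\Gamma(j)$. Consider such a line, through $c\in Y_i$. The only point of it
that can belong to $Y_{i'}$ is obtained by replacing $c_j$ with $c_j+e_i+e_{i'}$,
and this point is in $V$ iff $i'\in\Gamma(j)$. So the line has exactly one point in
$Y_{i'}$ when $i'\in\Gamma(j)$, and none otherwise. Each grid point lies on exactly
one line in direction $j$. It follows that $\#X_j=N$, and that \eqref{e.lift} holds.

For a general matrix, let $s$ be its largest entry. Form a matrix of zeros and ones
with rows $(j,t)$ and columns $(i,t')$, where $t,t'\in\mathbb Z/s\mathbb Z$, by
placing a one exactly when $t'-t\in\{0,\dots,a_{ji}-1\}$. Apply the construction to
it, and take unions over $t$ and over $t'$. The resulting sets satisfy
\eqref{e.lift}.

Now let $q\le p$. Given $f$ and $g$, let $f_i$ be the $L^p$ mean of $f$ on $Y_i$,
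and $g_j$ the $L^{q'}$ mean of $g$ on $X_j$. By \eqref{e.lift} there are $Na_{ji}$
pairs $y\le x$ in $Y_i\times X_j$, and the uniform distribution on them has uniform
marginals. Since $1/p+1/q'\le1$, H\"older's inequality bounds the average of
$f(y)g(x)$ over these pairs by $f_ig_j$. Hence
\[
\int I(f\sigma)\,g\,d\omega\le\frac1N\sum_{i,j}a_{ji}f_ig_j\sigma_i\omega_j,
\]
with equality if $f$ and $g$ are constant on each $Y_i$ and each $X_j$. As
$\|f\|_{L^p(\sigma)}^p=\sum f_i^p\sigma_i$ and
$\|g\|_{L^{q'}(\omega)}^{q'}=\sum g_j^{q'}\omega_j$, the claim follows by duality.
For $n>4$, append zero coordinates to all points.

\subsection*{From Atoms to Weights}

It remains to deduce Theorems~\ref{t.three}(b) and~\ref{t.four}(a) from
\eqref{e.ex3} and \eqref{e.ex4}. After dilating, and appending zero coordinates, we
can assume that the atoms are in $\mathbb Z^n$.

Spread an atom of $\sigma$ at $y$ uniformly over the cube $y+(-\frac15,0)^n$, or
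over $y+(-\frac25,-\frac15)^n$ if it is ballast. Spread an atom of $\omega$ at $x$
over $x+(0,\frac15)^n$, or over $x+(\frac15,\frac25)^n$ if it is ballast. A point
in the cube of $y$ lies below a point in the cube of $x$ iff $y\le x$. So the
operators see only averages over cubes, and the lower bounds for $\fN$ and $\fR$
persist.

The averages of an indicator function form a function $0\le h\le1$ on the atoms. If
the testing inequality holds with constant $C$ for each set $\{h>t\}$, then the
inequalities of Minkowski and Jensen give
\[
\|I(h\sigma)\|_{L^p(\omega)}\le C\int_0^1\sigma(\{h>t\})^{1/p}\,dt
\le C\Bigl[\int h\,d\sigma\Bigr]^{1/p}.
\]
So the bound for $\fS$ in \eqref{e.ex3} persists. So does the bound for $\fT$ in
\eqref{e.ex4}, because a box $R_a$ that meets the cubes of two points that are not
collinear contains the whole cube of their ballast. The dual bounds are symmetric.

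Multiplying $\omega$ by $t$ multiplies all our constants by $t^{1/p}$. Thus, in
either example, we have a sequence of pairs of bounded densities whose testing
constants are at most one, while $\fN$, respectively $\fR$, tends to infinity. By
Section~\ref{s.lower}, also $\fA\le1$. Use an increasing affine change of each
coordinate to move the $m$th pair into
\[
(m,m+1)\times(2^{-m},2^{1-m})\times(0,1)^{n-2},\qquad m\ge1,
\]
and add the pairs. Points in different blocks are not comparable, so $I$ is the
$\ell^p$ direct sum of the individual operators. Hence $\fA$ and the testing
constants are still at most one, while $\fN$, respectively $\fR$, is infinite. This
completes the proofs of Theorems~\ref{t.three} and~\ref{t.four}.

\section{The Covering Lemmas}\label{s.cover}

We prove here the three lemmas used above. None of them makes an assumption about
doubling or product structure.

\subsection*{The One Variable Formulation}

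This is the bisection argument of Christ and Kiselev \cite{CK}, arranged to allow
atoms.

\begin{lemma}\label{l.one}
Let $\tau$ be a probability measure on $\R$. There is a countable family
$\mathcal J$ of intervals, with points $t_J\in J$, such that
\[
\sum_{J\in\mathcal J}\tau(J)^{1+\epsilon}\le(1-2^{-\epsilon})^{-1},
\qquad\epsilon>0,
\]
and such that, for $\tau\otimes\tau$ almost every pair $s\le s'$, there is a
$J\in\mathcal J$ with $s,s'\in J$ and $s\le t_J\le s'$.
\end{lemma}

\begin{proof}
Generation zero is $\{\R\}$. Given an interval $J$ of generation $k$, let
$t_J\in J$ be a median of $\tau$ restricted to $J$. Thus $J\cap(-\infty,t_J)$ and
$J\cap(t_J,\infty)$ each have measure at most $\tau(J)/2$. Put these intervals in
generation $k+1$, discarding any of measure zero.

The intervals of generation $k$ are disjoint, and each has measure at most
$2^{-k}$. So they contribute at most $2^{-k\epsilon}$ to the sum. If $s\le s'$ are
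in $J$, and $s\le t_J\le s'$ fails, then both lie on the same side of $t_J$. So a
pair that is never separated either lies in a discarded interval, or lies within a
single interval of each generation. The pairs of the first kind form a null set.
Those of the second kind have measure at most $2^{-k}$ for every $k$.
\end{proof}

\subsection*{The Formulation in Three Variables}

Recall that $\delta=10^{-6}$, and that good pairs are defined by \eqref{e.good}.

\begin{lemma}\label{l.good}
For any finite measures $\mu,\nu$ on $\R^3$, the good pairs have $\mu\otimes\nu$
measure at least $\Lambda/2$, where $\Lambda$ is as in \eqref{e.Lambda}.
\end{lemma}

\begin{proof}
For $S\subset\{1,2,3\}$, consider the closed octant
\[
O_S(y):=\{u\mid u_i\le y_i\text{ for }i\in S,\ u_i\ge y_i\text{ for }i\notin S\}.
\]
Say that $y$ is \emph{central} for a probability measure $m$ if, for some $S$, both
$O_S(y)$ and the opposite octant $O_{S^c}(y)$ have measure at least $\delta$. We
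claim that the central points have measure at least $3/4$.

Suppose instead that the set $E$ of the other points has $m(E)>1/4$. Choose $17$
points independently, according to $m$ conditioned on $E$. The theorem of Erd\H os
and Szekeres \cite{ES} says that a sequence of $(r-1)^2+1$ real numbers has a weakly
monotone subsequence of length $r$. Order our points by the first coordinate. Five
of them are then monotone in the second coordinate, and three of these five in the
third. So there are always three of the samples, $u,y,u'$, and a set $S$, with
$u\in O_S(y)$ and $u'\in O_{S^c}(y)$. But for a fixed triple of distinct indices
and a fixed $S$, this event has probability at most
\[
\sup_{y\in E}\frac{m(O_S(y))\,m(O_{S^c}(y))}{m(E)^2}\le16\delta .
\]
Since $17^3\cdot8\cdot16\delta<1$, we have a contradiction, and the claim holds.

Apply the claim to the normalized restriction of $\mu$ to each $R_x$, and to the
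normalized restriction of $\nu$ to each $R_y^*$, whenever these restrictions are
not zero. By Fubini's theorem, outside a set of pairs $y\le x$ of measure at most
$\Lambda/2$, the point $y$ is central for the first measure and $x$ is central for
the second. Fix such a pair, and let $S$ and $S'$ be the corresponding sets of
coordinates.

The four sets $S\cap S'$, $S\setminus S'$, $S'\setminus S$ and $(S\cup S')^c$
partition $\{1,2,3\}$, so one of them is empty. This is the step that has no analog
in four variables. We are free to replace $S$ or $S'$ by its complement, and so we
can assume that $S'\subset S$. Set $z_i:=y_i$ for $i\in S$, and $z_i:=x_i$ for
$i\notin S$. Then
\[
R_x\cap O_S(y)\subset R_z,\qquad R_y^*\cap O_{S'}(x)\subset R_z^* .
\]
These inclusions give \eqref{e.good}, so the pair is good.
\end{proof}

\subsection*{A Second Formulation}

The weak type estimate needs a statement about a single measure. The selection
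below resembles that of C\'ordoba and Fefferman \cite{CF}, but each box is compared
with one earlier box at a time.

\begin{lemma}\label{l.cover}
Let $\omega$ be a measure on $\R^3$. Let $Z$ be a Borel set of finite measure such
that $R_z^*\subset Z$ for all $z\in Z$. There is a countable set $W\subset Z$ with
\begin{gather}
\sum_{w\in W}\omega(R_w^*)\le2\delta^{-1}\omega(Z),\label{e.pack}\\
\sup_{w\in W}\omega(R_z^*\cap R_w^*)\ge\frac\delta2\,\omega(R_z^*),
\qquad z\in Z.\label{e.cover}
\end{gather}
\end{lemma}

\begin{proof}
Call $W\subset Z$ \emph{separated} if, for distinct $w,w'\in W$,
\[
\omega(R_w^*\cap R_{w'}^*)<\delta\min\bigl(\omega(R_w^*),\omega(R_{w'}^*)\bigr).
\]
We first show that every finite separated set satisfies \eqref{e.pack}. Apply
Lemma~\ref{l.good} with $\mu$ the counting measure on $W$, and $\nu=\one_Z\omega$.
Then $\Lambda$ is the left side of \eqref{e.pack}.

Let $(w,x)$ be a good pair with $w\in W$, and let $z$ be as in \eqref{e.good}. If
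$w'\in W$ and $w'\le z$, then $R_z^*\subset R_w^*\cap R_{w'}^*$. Hence
$\omega(R_w^*\cap R_{w'}^*)\ge\delta\omega(R_w^*)$, which forces $w'=w$. So
$\mu(R_z)=1$, and therefore $\mu(R_x)\le1/\delta$. It follows that the good pairs
have measure at most $\omega(Z)/\delta$. This gives \eqref{e.pack}.

Now, for $k=0,1,2,\dots$, let
\[
Z_k:=\{z\in Z\mid2^{-k-1}\omega(Z)<\omega(R_z^*)\le2^{-k}\omega(Z)\}.
\]
Start from the empty set. At stage $k$, add points of $Z_k$ for as long as the set
can be kept separated. By what we just proved, each stage ends after finitely many
steps, and the final set $W$ satisfies \eqref{e.pack}.

The inequality \eqref{e.cover} is clear if $z\in W$ or $\omega(R_z^*)=0$. Any other
$z$ lies in some $Z_k$, and could not be added at stage $k$. So it fails to be
separated from some $w\in W\cap Z_j$ with $j\le k$. For this $w$ we have
$\omega(R_w^*)\ge\frac12\omega(R_z^*)$, and \eqref{e.cover} follows.
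\end{proof}

\end{document}
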